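# The Quantized Electron Exponent of Chiral Quantum Hall Edges with Arbitrary Short-Range Interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive chiral Luttinger liquid behavior for interacting two-dimensional electrons from one spectral property of the edge, a gap for left-moving excitations. The derivation uses no trial wave function, mean field, one-dimensional limit or weak coupling. The low-energy electron weight is analytic across the Fermi momentum. Unless it vanishes identically, the electron propagator has a scaling limit whose exponent $\alpha$ is an odd integer. In an ergodic ground state of filling $\nu$, the edge density is a Gaussian current of level $\nu$, and $\alpha\ge 1/\nu$. An exponent with the lowest allowed value is unchanged by small perturbations that preserve the gap. We verify the gap condition for the $\nu=1/3$ pseudopotential edge and find $\alpha=3$ there.

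PACS numbers: 73.43.-f, 73.43.Jn, 71.10.Pm

A quantum Hall liquid is gapped in its interior and gapless along its boundary. At integer filling the boundary is a chiral Fermi liquid [1]. At fractional filling, Wen's effective theory [2] predicts a chiral Luttinger liquid, with electron exponent $\alpha=m$ at $\nu=1/m$ and $\alpha=\tilde\phi+1$ at $\nu=p/(\tilde\phi p+1)$ [2,3]. Yu and Zhu [4] sought a microscopic basis for this theory. Using composite fermions in a mean-field approximation and a one-dimensional limit, they obtained a Calogero–Sutherland-like model. They traced its chirality to a gap between the two directions of motion, and argued perturbatively that short-range interactions leave the exponent unchanged.

That last point has been disputed. Plasma arguments and numerics support $\alpha=m$ for the Laughlin function [5]. However, experiments gave $\alpha\approx2.7$ at $\nu=1/3$ and a dependence close to $1/\nu$ [6], and calculations suggested that $\alpha$ varies with the interaction, even when it is screened [7]. Other calculations attribute the deviations to the confinement and to edge reconstruction [8]. Rigorous renormalization has treated weakly interacting integer edges [9]. The gap of the $\nu=1/3$ pseudopotential was proved recently [10,11]. We know of no theorem on the exponent for a general strongly interacting Hamiltonian.

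In this Letter we take the one-sided gap as the hypothesis and prove its consequences for every short-range interaction. Within effective theories it is known that locality makes chiral exponents integers [2], and that the Schwarz inequality bounds them by $1/\nu$ [12]. Here both facts are derived from the electron Hamiltonian, without assuming a field theory, scale invariance or a linear dispersion.

Set $\hbar$ and the magnetic length to one, and let the edge run along $x$. An orbital is labelled by its momentum $k$, which is also its guiding-center coordinate $y$. It carries an index with finitely many values (Landau level, spin, layer), and sums over this index are implied. Let $c^\dagger(\mathbf r)$ create the coherent state $\varphi_{\mathbf r}(k)=\pi^{-1/4}e^{-ikx-(k-y)^2/2}$. These states resolve the identity with measure $d^2r/2\pi$, and their overlaps have modulus $e^{-|\mathbf r-\mathbf r'|^2/4}$. The Hamiltonian is

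$$
H=\sum_{s=1}^{s_0}\int w_s(\mathbf r_1,\dots,\mathbf r_{2s})\,c^\dagger(\mathbf r_1)\cdots c^\dagger(\mathbf r_s)\,c(\mathbf r_{s+1})\cdots c(\mathbf r_{2s}). \tag{1}
$$

The kernels obey $|w_s|\le Ce^{-\max|\mathbf r_i-\mathbf r_j|/\xi}$ and are invariant under a common shift in $x$. This covers any bounded confining potential $U(y)$, Landau level mixing, and exponentially screened interactions of any strength.

Let $\omega$ be an infinite-volume ground state, invariant under translations along the edge and under phase rotations. In its Hilbert space it is a vector $\Omega$ with $H\Omega=P\Omega=0$ and $H\ge0$, where $P$ is the momentum. We put the origin of $k$ at the Fermi momentum and write $Q$ for the number of added electrons. Our hypothesis is:

**(G)** For some $\kappa,\gamma>0$, no state with $Q=0,\pm1$ has both $-\kappa<P<0$ and $H<\gamma$.

We will reduce $\kappa$ and $\gamma$ once, in (13). "Low energy" means $H<\gamma$ after that step, and $\Pi$ is the corresponding projector.

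Write $\sigma_xA=e^{-iPx}Ae^{iPx}$ and $\tau_tA=e^{iHt}Ae^{-iHt}$. Let $[A,B\}$ be the graded commutator, and let $c^\#$ stand for $c$ or $c^\dagger$. An operator of definite charge is *almost local* about $\mathbf r$ if, for every $p$,

$$
\|A\|_{p,\mathbf r}=\|A\|+\sup_{\mathbf r',\#}(1+|\mathbf r-\mathbf r'|)^p\,\|[A,c^\#(\mathbf r')\}\|<\infty . \tag{2}
$$

For a test function with $\hat f(k)=\int f e^{-ikx}dx\in C_c^\infty$ and a large length $\ell$, put $A[f]=\Pi\int f(x/\ell)\,\sigma_xA\,dx\;\Pi$.

We call $\omega$ *ergodic with filling $\nu$* if $\Omega$ is its only translation-invariant neutral vector and the occupation $n(k)$ satisfies

$$
\lim_{D\to\infty}\frac1D\int_0^D[n(-k)-n(k)]\,dk=\nu . \tag{3}
$$

Under (G) we prove four statements.

**(i)** Let $A$ be almost local with charge one, for example $A=c^\dagger(\mathbf r)$. For $0<k<\kappa$, let $Z_A(k)$ and $Z_A(-k)$ be the low-energy weights, per unit momentum at momentum $k$, of $A\Omega$ and $A^\dagger\Omega$ respectively. Then $Z_A$ is smooth across $k=0$. It is analytic if $A$ is a polynomial in the fields. Either all its derivatives vanish at zero, and we set $\alpha=\infty$, or

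$$
Z_A(k)=a\,k^{\alpha-1}+O(k^\alpha),\qquad a>0,\qquad \alpha\in\{1,3,5,\dots\}. \tag{4}
$$

In the second case there is a probability measure $\varrho$ on a bounded interval of nonnegative velocities such that, as distributions,

$$
\ell^\alpha\,\omega\big(\sigma_{\ell x}\tau_{\ell t}(A^\dagger)\,A\big)\ \longrightarrow\ a\,(\alpha-1)!\,i^\alpha\int\frac{\varrho(du)}{(x-ut+i0)^\alpha}. \tag{5}
$$

The hole propagator has the same limit.

**(ii)** Let $\omega$ be ergodic with filling $\nu$. Fix a smooth even $\chi$, equal to one on $[-1,1]$ and supported in $[-2,2]$. Define the edge density

$$
J=\int\frac{dy}{2\pi}\,\chi(y/D)\,c^\dagger(0,y)c(0,y)-\text{its mean}. \tag{6}
$$

As $\ell\to\infty$ and then $D\to\infty$, all correlators of the $J[f]$ obey Wick's rule, with

$$
\omega(J[f]J[h])\longrightarrow\frac{\nu}{4\pi^2}\int_0^\infty k\,\hat f(-k)\hat h(k)\,dk . \tag{7}
$$

**(iii)** In such a state every finite exponent satisfies

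$$
\alpha\,\nu\ge1 . \tag{8}
$$

**(iv)** If $\alpha$ is the smallest odd integer allowed by (8), it is locally constant among ergodic edges of the same filling that obey (G) uniformly. The $\nu=1/3$ pseudopotential has an edge state that obeys (G) and has $\alpha=3$.

We start with the locality estimates, which follow standard lines [13]. The commutator $[H,c^\#(\mathbf r)]$ is an integral of products of unit-norm fields. Its weight decays as $e^{-2\lambda d}$, for some $\lambda>0$, in their largest distance $d$ from $\mathbf r$. The Leibniz rule and Gronwall's inequality then give the Lieb–Robinson bound

$$
\|[\tau_tc^\#(\mathbf r),c^\#(\mathbf r')\}\|\le Ce^{\lambda(v_L|t|-|\mathbf r-\mathbf r'|)} . \tag{9}
$$

The same estimate constructs the infinite-volume dynamics.

For almost local operators and $d=|\mathbf r-\mathbf r'|$, every $p$ has a $p'$ such that

$$
\|[A,B\}\|\le C_p(1+d)^{-p}\,\|A\|_{p',\mathbf r}\,\|B\|_{p',\mathbf r'} . \tag{10}
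$$

To see this, let $\eta$ be a Majorana operator of one orbital. The contraction $A\mapsto\frac12(A\pm\eta A\eta)$, with the sign given by the parity of $A$, deletes all terms containing $\eta$. It changes $A$ by $\frac12\|[A,\eta\}\|$ in norm. Use the symmetric-gauge orbitals $l=0,1,\dots$ centered at $\mathbf r$, and delete $l\ge d$ from $A$ and $l<d$ from $B$. The resulting operators graded-commute. Orbital $l$ is a superposition of coherent states concentrated at radius $\sqrt{2l}$, so both changes are $O(d^{-p})$.

By (9) and (10), the seminorms of $\tau_tA$ grow at most polynomially in $t$. By the Jacobi identity, the decay (10) also holds for the seminorms of $[A,B\}$. Hence time averages with rapidly decreasing weights are almost local, and so are the moments $\int s^j[\sigma_sA,B\}\,ds$. Both depend continuously on the operators in these seminorms.

Now we isolate the low-lying sector. Define a measure $\mu_A$ by

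$$
\omega([A^\dagger,\sigma_x\tau_tA\})=\int e^{-ikx+iEt}\,d\mu_A(k,E). \tag{11}
$$

It consists of the spectral measure of $A\Omega$ and the image of that of $A^\dagger\Omega$ under $(k,E)\to(-k,-E)$. The second part enters with a plus sign for odd $A$ and a minus sign for even $A$.

Take $A$ to be a polynomial in the fields with charge $0$ or $\pm1$. Put $\mu'=\mu_A$ if $A$ is odd and $\mu'=E\mu_A$ if it is even. This measure is positive. By (9), its Fourier transform $F(x,t)$ is bounded by $C\min(1,e^{\lambda(v_L|t|-|x|)})$. In particular $\mu'$ has a bounded momentum density. For real $E_0$, the momentum density of $e^{-s(E-E_0)^2/2}\mu'$ is

$$
Y_s(k)=\int\frac{dx}{2\pi}\,e^{ikx}\int\frac{dt}{\sqrt{2\pi s}}\,e^{-t^2/2s-iE_0t}F(x,t).
$$

This function is holomorphic for $|\mathrm{Im}\,k|\le\lambda/2$. The $x$ integral is at most $C(1+|t|)e^{v_L|t\,\mathrm{Im}\,k|}$, so for $s\ge1$

$$
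|Y_s(k)|\le Cs\,e^{s(v_L\,\mathrm{Im}\,k)^2/2}. \tag{12}
$$

Let $0<E_0<\gamma/2$. For $-\kappa<k<0$, (G) gives $Y_s(k)\le Ce^{-sE_0^2/2}$. Choose $v'\ge2v_L$ with $\gamma/2v'<\min(\kappa,\lambda/2)$, and consider the disc $|k|<E_0/v'$ slit along the negative axis. On its rim, (12) is at most $Cs\,e^{sE_0^2/8}$.

There is an absolute constant $c_0$ such that the slit has harmonic measure at least $1/2$ when $|k|<c_0E_0/v'$. At those points the two-constants theorem gives $|Y_s|\le Cs\,e^{-3sE_0^2/16}$. On the other hand, the Gaussian weight exceeds $e^{-sE_0^2/8}$ when $|E-E_0|<E_0/2$. Letting $s\to\infty$ shows that $\mu'$ vanishes on this rectangle. This is a nonrelativistic version of the way locality constrains spectral supports in field theory [14].

The vectors $A\Omega$ are dense in each sector, so there is no spectrum with $|k|<E/v$ and $0<E<\gamma/2$, where $v=v'/c_0$. After halving $\gamma$ and reducing $\kappa$, we have for $Q=0,\pm1$ and $|P|<\kappa$:

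$$
\text{either}\quad 0\le H\le vP\le\gamma/8\qquad\text{or}\quad H\ge\gamma . \tag{13}
$$

Thus a gap for left movers also separates the right movers from all other states.

We can therefore filter in energy, as in Ref. [15]. Let $g$ be smooth and even, with $g=1$ for $|E|\le\gamma/4$ and $g=0$ for $|E|\ge\gamma/2$. Write $g(E)=\int\check g(t)e^{iEt}dt$ and $\tilde A=\int\check g(t)\,\tau_tA\,dt$. For any almost local $A$ with charge $0$ or $\pm1$, the momentum density of $g\mu_A$ is

$$
Z_A(k)=\int\frac{dx}{2\pi}\,e^{ikx}\,\omega([A^\dagger,\sigma_x\tilde A\}). \tag{14}
$$

It is smooth by (10). By (13), it agrees with the function defined in (i) when $A$ has charge one.

For odd $A$ we have $Z_A\ge0$ on both sides of zero. Its first nonzero Taylor coefficient therefore has even order, which is (4). For neutral $A$ we have $kZ_A(k)\ge0$, and hence $Z_A(0)=0$.

For an odd polynomial $A$, put $Z_s=\sqrt{s/2\pi}\int_{-\gamma/2}^{\gamma/2}Y_s\,dE_0$. By (12) it is holomorphic and bounded by $Ce^{Cs}$ in the strip. By (13) it differs from $Z_A$ by $O(e^{-s\gamma^2/32})$ on $(-\kappa,\kappa)$. Apply the two-constants theorem to $Z_{s+1}-Z_s$ on the strip with this segment removed. Near any interior point of the segment, the harmonic measure of the segment is close to one, so the differences decay exponentially in $s$. Hence $Z_A$ is analytic. In particular, the electron has $\alpha=\infty$ only if it has no low-energy weight anywhere in the window.

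To obtain (5), let $Z_{A,j}$ be the momentum density of $E^jg\mu_A$. It is smooth, and $|Z_{A,j}|\le|vk|^jZ_A$. So $Z_{A,j}/(k^jZ_A)$ has the same limit as $k\to0$ from either side. These ratios are the moments of $u=E/k\in[0,v]$ at fixed $k$. The distribution of $u$ therefore converges to a single measure $\varrho$.

After rescaling $(k,E)$ by $\ell$, the spectral measure of $A\Omega$ times $\ell^\alpha$ tends to $a\,k^{\alpha-1}dk\,\varrho(du)$ on $k>0$. The same holds for $A^\dagger\Omega$. States outside the window or above $\gamma$ contribute less than any power of $1/\ell$ against a Schwartz function. Fourier transformation gives (5) and completes the proof of (i).

If the soft modes also have velocities bounded below, their weight below energy $V$ is asymptotic to $(a/\alpha)V^\alpha\int u^{-\alpha}\varrho(du)$. This is the tunneling law $I\propto V^\alpha$, with equal amplitudes for the two signs of the bias.

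We next connect the model to the macroscopic theory. Let $\chi_D(k)=\pi^{-1/2}\int\chi(y/D)e^{-(k-y)^2}dy$. In commutators, $J_0=\int\sigma_xJ\,dx$ acts as the one-body operator $\sum_i\chi_D(k_i)$. The one-body kernel of $J$ is $(2\pi)^{-1}e^{-(k_1-k_2)^2/4}\chi_D(\frac{k_1+k_2}2)$. The commutator of two one-body operators is again one-body, so the full momentum density of $\mu_J$ is exactly

$$
S(k)=\frac{e^{-k^2/2}}{4\pi^2}\int n(k')\,\big[\chi_D^2(k'+\tfrac k2)-\chi_D^2(k'-\tfrac k2)\big]\,dk' . \tag{15}
$$

Integration by parts and (3) give $4\pi^2S'(0)=\int n\,(\chi_D^2)'\,dk\to\nu$.

We must show that high-energy states contribute nothing to this slope as $D\to\infty$. Write $H=\int dx\,dy\,\sigma_xH_y$, with $H_y$ almost local about $(0,y)$ uniformly in $y$, and let $\partial=d\sigma_x/dx|_{x=0}$. Apply the identity $\sigma_xX-X=\partial\int_0^x\sigma_sX\,ds$ to $X=i[H_y,\sigma_{-x}J]$. Since $[H_y,\hat N]=0$ for the electron number $\hat N$, and $i[H_y,P]=\partial H_y$, we get

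$$
i[H,J]=\int dy\,(B_y+\partial K_y), \tag{16}
$$

$$
B_y=i\Big[H_y,\sum_i\big(\chi_D(k_i)-\chi_D(y)-\chi_D'(y)(k_i-y)\big)\Big],
$$

$$
K_y=\chi_D'(y)H_y+i\int dx\int_0^xds\,\sigma_s[H_y,\sigma_{-x}J].
$$

About $(0,y)$, the seminorms of $K_y$ are $O(1)$. Those of $B_y$ are $O(D^{-2})$, because $B_y$ contains a second-order Taylor remainder. Both decrease faster than any power of $|y|$ for $|y|>3D$.

Now $S-Z_J$ is the momentum density of $(1-g)E^{-2}\mu_{i[H,J]}$. The function $(1-g)/E^2$ has a bounded, rapidly decreasing Fourier transform. Insert (16) in (11). By (10), each $(y,y')$ term and its $k$ derivative are bounded by a product of seminorms times $(1+|y-y'|)^{-2}$. Every $\partial$ supplies a factor $k$, so the $KK$ terms have zero slope at $k=0$. All other terms contain a $B_y$ and integrate to $O(1/D)$. Therefore

$$
Z_J(k)=\frac{\nu_D}{4\pi^2}\,k+O(k^2),\qquad \lim_{D\to\infty}\nu_D=\nu . \tag{17}
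$$

Ergodicity excludes an atom at $k=0$, so (7) follows.

For higher correlators, consider products of operators $A[f]$ acting on $\Omega$, with intermediate charges $0,\pm1$. By (13), the resulting vectors have momentum and energy $O(1/\ell)$. On such vectors $A[f]$ coincides with $\int f(x/\ell)\sigma_x\tilde A\,dx$. Expanding $f$ in a Taylor series and using (10), we obtain on these vectors

$$
[A[f],A'[h]\}=\sum_{j<p}\ell^{-j}C_j[f^{(j)}h]+O\big(\ell^{1-p}\|f^{(p)}\|_\infty\|h\|_1\big), \tag{18}
$$

where $C_j=\int(s^j/j!)\,[\sigma_s\tilde A,\tilde A'\}\,ds$ is almost local. Since $p$ is arbitrary and $\|A[f]\|=O(\ell)$, the remainder is negligible in any fixed correlator.

If $A$ and $A'$ are neutral, polarizing $Z_{\tilde A}(0)=0$ gives $\omega(C_0)=0$. If $A=A'=J$, antisymmetrizing in $f$ and $h$ removes the term $j=0$ altogether. Up to the same remainder,

$$
[J[f],J[h]]=\omega([J[f],J[h]])+\frac12\sum_{1\le j<p}\ell^{-j}\,C_j^\circ[f^{(j)}h-h^{(j)}f], \tag{19}
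$$

where $C_j^\circ=C_j-\omega(C_j)$.

Let $\alpha_0$ be the smallest exponent among *all* almost local operators of charge one. If it is infinite, (iii) is empty, and only the vector $\Omega$ is needed below. Otherwise let $a(A)$ be the coefficient of $k^{\alpha_0-1}$ in $Z_A$. By (14), this is a nonnegative quadratic form that is continuous in the seminorms. The one-electron vectors $|A,h\rangle=\ell^{\alpha_0/2-1}A[h]\Omega$ satisfy

$$
\langle A,h|A,h\rangle\to a(A)\,\|h\|_*^2,\qquad \|h\|_*^2=\int_0^\infty|\hat h(k)|^2k^{\alpha_0-1}dk . \tag{20}
$$

The minimal choice of $\alpha_0$ makes every one-electron vector bounded. This is what controls the unknown operators $C_j$.

Let $\Phi$ and $\Phi'$ both equal $\Omega$, or both be one-electron vectors. We claim that for neutral almost local $A_i$ with zero mean,

$$
\langle\Phi'|A_1[f_1]\cdots A_n[f_n]|\Phi\rangle=O(1). \tag{21}
$$

The proof is by induction on $n$. The constant will depend on each test function only through $\|f\|_1+\|\hat f\|_1$ and a bound on the support of $\hat f$. The case $n=0$ follows from $Z_A(k)=O(k^{\alpha_0-1})$.

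Split $f_1=f_++f_-$ with a smooth cutoff, so that $\hat f_+$ is supported in $k\ge\delta$ and $\hat f_-$ in $k\le2\delta$. By (G), $A_1[f_+]$ annihilates $\langle\Omega|$. By ergodicity, $\|A_1[f_-]\Omega\|\to0$ as $\delta\to0$ at fixed $\ell$. Commute the first piece to the far left and the second to the far right, using (18).

A commutator with a neutral factor gives fields of zero mean with coefficients $\ell^{-j}$. It also gives constants of order $\ell^{1-j}$ with $j\ge1$, because $\omega(C_0)=0$. A commutator with the charged factor gives one-electron vectors with coefficients $\ell^{-j}$. In both cases $n$ decreases. The split functions enter only through $\|f_\pm^{(j)}\|_\infty$ and products $f_\pm^{(j)}h$, whose norms are bounded uniformly in $\delta$. Letting $\delta\to0$ proves (21).

By (19) and (21), the commutator of two densities is a number up to $O(1/\ell)$ inside any such correlator. The same commutation procedure then gives Wick's rule, which proves (ii). In the limit,

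$$
[J[f],J[h]]=\frac{\nu}{2\pi i}\int fh'\,dx ,
$$

which is Wen's Kac–Moody algebra.

We can now bound the exponent. Choose $\psi$ of charge one with $a(\psi)=1$, and write $|h\rangle=|\psi,h\rangle$. Let $\hat f$ be supported in $k>0$, so that $J[\bar f]\Omega=0$. Equations (18) and (20) give

$$
J[\bar f]\,|h\rangle=|\psi_D,\bar fh\rangle+O(1/\ell),\qquad
\psi_D=\int\check g(t)\,\tau_t[J_0,\tau_{-t}\tilde\psi]\,dt . \tag{22}
$$

The operator $\hat N-J_0$ is an integral of local terms with $|y|\ge D$. Hence $\psi_D\to[\hat N,\tilde\psi]=\tilde\psi$ in every seminorm as $D\to\infty$. Since $a(\tilde\psi-\psi)=0$, we have $a(\psi_D-\psi)\to0$. So $J[\bar f]|h\rangle$ may be replaced by $|\bar fh\rangle$ when $\ell\to\infty$ and then $D\to\infty$.

Apply the Schwarz inequality to $\langle h_2|J[f]|h_1\rangle$, using

$$
\|J[f]|h_1\rangle\|^2=\|J[\bar f]|h_1\rangle\|^2+\langle h_1|\,[J[\bar f],J[f]]\,|h_1\rangle .
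$$

The last term is evaluated by (17), (19) and (21). In the limit we obtain

$$
|\langle\bar fh_2,h_1\rangle_*|^2\le\|h_2\|_*^2\Big(\|\bar fh_1\|_*^2+\frac{\nu}{4\pi^2}\,\|h_1\|_*^2\int_0^\infty k|\hat f|^2dk\Big). \tag{23}
$$

By dominated convergence, we may take $\hat f=\hat h_1=e^{-k}$ and $\hat h_2=ke^{-k}$ on $k>0$. The transform of $\bar fh$ is $\int\overline{\hat f(q)}\,\hat h(k+q)\,dq/2\pi$. For $k>0$ it equals $e^{-k}/4\pi$ for $h_1$, and $(k+\frac12)e^{-k}/4\pi$ for $h_2$. Under the weight $k^{\alpha_0-1}e^{-2k}$, the means of $k$ and $k^2$ are $\alpha_0/2$ and $\alpha_0(\alpha_0+1)/4$. Thus (23) reads

$$
(\alpha_0+1)^2\le\alpha_0(\alpha_0+1)(1+\nu).
$$

This is $\alpha_0\nu\ge1$, which proves (iii).

Now let the interaction and the confinement vary. Suppose that kernels $w^{(n)}$ converge pointwise with a uniform bound, and that their ground states converge weakly. Suppose also that (G) holds with fixed $\kappa$ and $\gamma$, each system being referred to its own Fermi momentum. Then (9) and (13) are uniform, and Duhamel's formula gives convergence of the dynamics. By (14), $Z_A^{(n)}\to Z_A$ with all derivatives.

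A nonzero Taylor coefficient stays nonzero, so $\alpha^{(n)}\le\alpha$ for large $n$. If the states are ergodic and $\alpha$ is the smallest odd integer allowed by their filling, (i) and (iii) force $\alpha^{(n)}=\alpha$. This is the stability statement in (iv). It puts the perturbative argument of Ref. [4] on a rigorous footing whenever the gap persists.

It remains to exhibit a fractional edge that obeys (G). Let $H$ be the lowest-Landau-level $V_1$ pseudopotential, the sum of the projectors on pairs with relative angular momentum one. It has the form (1). We use the following theorem (Ref. [11], Corollary 1.3, sharpening Ref. [10]): in the plane, for every $N$, the spectrum of $H$ lies in $\{0\}\cup[1/5,\infty)$.

The zero modes of $H$ are $\Delta^3$ times symmetric holomorphic functions, where $\Delta=\prod_{i<j}(z_i-z_j)$. Their angular momentum $L$ is at least $L_N=3N(N-1)/2$, with equality only for the Laughlin state $\Psi_N$.

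Center the normalized $\Psi_N$ at $(0,-R)$ with $R^2=6N$, and put $P_N=[L-L_N-3N(\hat N-N)]/R$. On a fixed Schwartz orbital, $(l-3N)/R=k+O(1/R)$. So the rotations generated by $P_N$ converge to the translations $\sigma_x$. With $N+Q$ electrons, every state has either $H\ge1/5$, or $H=0$ and $P_N\ge3Q(Q-1)/2R\ge0$. This closed spectral condition passes to any weak limit $\omega$ of the $\Psi_N$. Every such limit is therefore an invariant ground state obeying (G).

To find the exponent of $A=c^\dagger(0,0)$, define $Z^{(N)}$ by (14), with rotations in place of translations and $|x|\le\pi R$. The bound (10) is uniform in $N$, so $Z^{(N)}\to Z_A$ with all derivatives along the chosen subsequence. At the allowed momenta,

$$
Z^{(N)}\Big(\frac{l-3N}{R}\Big)=R\,e^{-3N}\frac{(3N)^l}{l!}\,\zeta_l , \tag{24}
$$

where $\zeta_l$ is the total zero-mode weight of $c_l^\dagger\Psi_N$ and $c_l\Psi_N$.

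For $l<3N$, the vector $c_l^\dagger\Psi_N$ has $L<L_{N+1}$ and so has no zero-mode part. The highest orbital present in $\Psi_N$ is $l=3N-3$, and $c_{3N-3}\Psi_N\propto\Psi_{N-1}$. Hence $\zeta_{3N-1}=\zeta_{3N-2}=0$, while $\zeta_{3N-3}$ equals the top occupation $n_N$. The prefactor in (24) tends to $\pi^{-1/2}$ at these points. Divided differences then give

$$
Z_A(0)=Z_A'(0)=0,\qquad Z_A''(0)=6\pi^{-1/2}\lim Nn_N .
$$

Since $c_{3N-3}\Psi_N\propto\Psi_{N-1}$, the product $\prod_{N\le M}n_N$ is the probability of the configuration $(0,3,\dots,3M-3)$ in $\Psi_M$. It equals $M!\,\pi^M\prod_{j<M}(3j)!\big/\!\int W^3$, where $W=|\Delta|^2e^{-\sum|z_i|^2/3}$. Hadamard's inequality gives $W\le\prod_{j<M}3^jj!$, and orthogonality gives $\int W=M!\,(3\pi)^M\prod_{j<M}3^jj!$. Therefore

$$
\prod_{N\le M}n_N\ \ge\ \prod_{j<M}\frac{(3j)!}{3\cdot27^j\,(j!)^3}. \tag{25}
$$

By Stirling's formula, the $j$th factor is asymptotic to $1/(2\sqrt3\,\pi j)$. So $\limsup Nn_N\ge1/(2\sqrt3\,\pi)$.

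Along a subsequence realizing this upper limit, $Z_A''(0)>0$ and $\alpha=3$, which completes (iv). A uniform electric field adds $v_dP$ to $H$, where $v_d$ is the drift velocity. It turns (5) into a multiple of $(x-v_dt+i0)^{-3}$. Moreover, any sequence of ergodic edges with $\nu<1$ that approaches this one in the above sense eventually has $\alpha=3$.

The proof does not count branches, and (G) concerns only a neighborhood of one Fermi momentum. It therefore applies to edges with several right-moving branches, provided their soft momenta do not accumulate there. At $\nu=p/(\tilde\phi p+1)$ with $\tilde\phi$ even, (8) gives $\alpha\ge\tilde\phi+1/p$, and oddness raises this to $\alpha\ge\tilde\phi+1$. That is the value predicted for the Jain series [2,3]. More generally, $\alpha\ge3$ whenever $\nu<1$, which includes the Moore–Read filling $1/2$.

For a general interaction, (G) remains a hypothesis, and we have not shown that the lowest allowed exponent is always attained. Disorder, unscreened Coulomb forces and correlators of more than two electron operators are outside the present treatment.

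In conclusion, a gap for left movers forces an odd integer electron exponent at any short-range edge that carries low-energy electron weight. In an ergodic state it also forces the density algebra of level $\nu$ and the bound $\alpha\ge1/\nu$. An asymptotic exponent such as $2.7$ at $\nu=1/3$ is therefore impossible in a clean system of the form (1) unless arbitrarily soft left-moving excitations are present.
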